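# On self-avoiding walks in the plane: mutual avoidance via winding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that three independent uniform self-avoiding walks from the origin of $\mathbb Z^2$ are mutually avoiding with a probability that tends to zero as their lengths grow. The same holds for any odd number of walks when only cyclically consecutive ones are required to avoid each other. We also show that a long walk typically meets the union of an independent walk and any given non-trivial lattice rotation of the latter. The expected statement for two walks is not proved here. We show that it can fail only if the bi-infinite walk spontaneously breaks rotational symmetry and has tight winding. The proofs join two walks into a stationary bi-infinite one, whose winding is then controlled by a topological lemma.

## 1. Introduction

Self-avoiding walk is the basic lattice model of a linear polymer; see [13]. Several walks that leave a common vertex and avoid one another model a star polymer. In the plane, independent long walks are expected to form such a star only rarely. This article confirms that expectation for three or more arms.

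### 1.1. The model

We identify $\mathbb Z^2$ with $\mathbb Z+i\mathbb Z\subset\mathbb C$. A *walk* of length $n$ is a sequence $\gamma_0=0,\gamma_1,\dots,\gamma_n$ of distinct vertices whose steps $\sigma_j=\gamma_{j+1}-\gamma_j$ lie in $\{\pm1,\pm i\}$. Thus all our walks are self-avoiding. Infinite walks are defined in the same way.

Let $\mathrm{SAW}_n$ be the set of walks of length $n$, let $c_n$ be its cardinality, and let $\mathsf W_n$ be the uniform law on it. By submultiplicativity, the connective constant $\mu=\lim c_n^{1/n}$ exists, and $c_n\ge\mu^n$.

**Definition 1.1.** Two walks *avoid* each other if the origin is their only common vertex.

The *turn* $\tau_j\in\{0,\pm\pi/2\}$ at time $j$ is defined by $\sigma_j=\sigma_{j-1}e^{i\tau_j}$. We set $W_t=\tau_1+\dots+\tau_t$, and call $W_{n-1}$ the *winding* of a walk of length $n$.

### 1.2. Avoidance probabilities and counting exponents

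Independent samples of $\mathsf W_n$ and $\mathsf W_m$ avoid each other with probability
$$q(n,m)=\frac{c_{n+m}}{c_nc_m}.$$
Let $s_n(f)$ be the number of ordered $f$-tuples of mutually avoiding walks of length $n$. These are the uniform $f$-stars with labelled arms. Three independent samples of $\mathsf W_n$ are mutually avoiding with probability $s_n(3)/c_n^3$.

The predictions of Nienhuis [15] and Duplantier [4] are that
$$s_n(f)=n^{\gamma_f-1+o(1)}\mu^{fn},\qquad \gamma_1=\gamma_2=\tfrac{43}{32},\qquad \gamma_3=\tfrac{17}{16}.$$
The avoidance probabilities for two and three walks should therefore be $n^{-11/32+o(1)}$ and $n^{-31/32+o(1)}$. See also [11, Section 3.2.5]. Duplantier and Saleur [5] predicted that the winding is asymptotically Gaussian, with variance of order $\log n$.

### 1.3. What is known

In dimensions $d\ge5$, Hara and Slade [8] proved that $c_n\sim A\mu^n$, so that $q(n,m)$ has a positive limit. Markering [14] has studied the two-sided infinite walk in those dimensions.

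On $\mathbb Z^2$, uniform stars are known to have the same exponential growth rate as walks [17]. The upper bound on $c_n\mu^{-n}$ of Hammersley and Welsh [7] has recently been strengthened considerably by Lu [12]. Such results show that avoidance probabilities are not too small. Sub-ballisticity [3], now available with a rate [1], constrains the shape of a single walk.

As far as we know, neither of the two avoidance probabilities above has previously been shown to tend to zero on $\mathbb Z^2$. Nor is it known that $c_n\mu^{-n}\to\infty$.

### 1.4. The main results

Our first theorem settles the question for three walks. It assumes neither the existence of exponents nor any relation between the lengths.

**Theorem 1.2.** *Let $\Gamma^1,\Gamma^2,\dots$ be independent walks in $\mathbb Z^2$, with $\Gamma^j$ of law $\mathsf W_{n_j}$.*

1. *Let $k\ge3$ be odd. As $\min\{n_1,\dots,n_k\}\to\infty$,*
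$$\mathbb P\big(\Gamma^j\text{ avoids }\Gamma^{j+1}\text{ for }1\le j<k,\text{ and }\Gamma^k\text{ avoids }\Gamma^1\big)\to0 .$$
*In particular, $s_n(3)=o(c_n^3)$.*

2. *Let $\zeta\in\{i,-1,-i\}$. As $\min\{n_1,n_2\}\to\infty$,*
$$\mathbb P\big(\Gamma^1\text{ avoids both }\Gamma^2\text{ and }\zeta\Gamma^2\big)\to0 .$$

We obtain no rate of decay, and we do not prove that $q(n,m)\to0$. The next theorem describes what a failure of that statement would entail. Stationary laws and their entropy are defined in Section 2; the largest possible entropy is $\log\mu$.

**Theorem 1.3.** *Suppose that $q(n,m)$ does not tend to zero as $\min\{n,m\}\to\infty$. Then both of the following hold.*

1. *There is an ergodic stationary law on bi-infinite walks, of entropy $\log\mu$, under which the variables $W_t$, $t\ge1$, are tight, and whose images under the four lattice rotations are distinct.*
2. *There are $K,c>0$ such that, for every $m\ge1$, at least $c\mu^m$ elements of $\mathrm{SAW}_m$ have winding in $[-K,K]$.*

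**Corollary 1.4.** *On $\mathbb Z^2$, the following hold.*

1. *If there are at most three ergodic stationary laws of entropy $\log\mu$, then $q(n,m)\to0$ and $c_n\mu^{-n}\to\infty$.*
2. *If the absolute value of the winding tends to infinity in probability under $\mathsf W_n$, then $c_n\mu^{-n}\to\infty$.*
3. *Unconditionally, $\liminf_n c_n\mu^{-n}\ge4$.*

### 1.5. The ideas of the proof

Two walks that avoid each other may be joined at the origin, one as the past and the other as the future. If avoidance has non-vanishing probability, the joined walk has a non-zero local limit. The argument then has three steps.

First, the limit is invariant under a shift by two units of time. The reason is that two steps may be added to either arm at a place that the other arm cannot reach. This step rearranges Kesten's proof of his ratio limit theorem [10]. It uses patterns that enclose their own interior, a device of Duminil-Copin, Glazman, Hammond and Manolescu [2].

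Second, the limit is dominated by a product measure, so the future avoids some *deterministic* infinite walk with positive probability. We show that the winding between any two times at which this happens is at most $4\pi$. The tool is the secant map from Hopf's proof of the turning tangent theorem [9].

Third, bounded winding makes the direction of the current step lift to a real-valued stationary process. The lift is constructed as in the theorem of Gottschalk and Hedlund [6]. Invariance under time reversal or under a rotation would force the law of this lift to equal a non-trivial translate of itself, which is impossible. On the other hand, two walks that avoid each other have time-reversed local statistics, so an odd cycle of avoidance would produce a reversal-invariant law.

**Structure of the paper.** Section 2 fixes notation and states the outside inputs. Sections 3, 4 and 5 carry out the three steps. Section 6 derives the results stated above.

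## 2. Notation and inputs

### 2.1. Bi-infinite walks

Let $\Omega$ be the set of injective nearest-neighbour paths $X=(X_t)_{t\in\mathbb Z}$ with $X_0=0$, carrying the product topology. Steps $\sigma_j$, turns $\tau_j$ and the sums $W_t$ are defined as before.

The *past* and *future* of $X$ are the infinite walks $X^-=(X_{-t})_{t\ge0}$ and $X^+=(X_t)_{t\ge0}$. The map $X\mapsto(X^-,X^+)$ identifies $\Omega$ with the set of ordered pairs of infinite walks that avoid each other.

The shift and the time reversal are given by
$$(\theta X)_t=X_{t+1}-X_1,\qquad (RX)_t=X_{-t},$$
and they satisfy $\theta R=R\theta^{-1}$. The same formula defines $\theta$ on one-sided infinite walks. For $\zeta\in\{\pm1,\pm i\}$, set $(\zeta X)_t=\zeta X_t$.

A *stationary law* is a $\theta$-invariant probability measure $\nu$ on $\Omega$. Its images under reversal and rotation are denoted by $R\nu$ and $\zeta\nu$. Let $H_m(\nu)$ be the Shannon entropy of $(\sigma_0,\dots,\sigma_{m-1})$ under $\nu$. The *entropy* of $\nu$ is
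$$h(\nu)=\lim_m H_m(\nu)/m=\inf_m H_m(\nu)/m.$$
Since $H_m(\nu)\le\log c_m$, we have $h(\nu)\le\log\mu$.

### 2.2. Types and ergodic components

**Definition 2.1.** An infinite walk $F$ has *type* $\nu$, where $\nu$ is a stationary law, if every finite word $w$ occurs in the step sequence of $F$ with limiting frequency $\nu\big((\sigma_0,\dots,\sigma_{|w|-1})=w\big)$.

A walk has at most one type, which we denote by $\operatorname{type}(F)$. Clearly $\operatorname{type}(\zeta F)=\zeta\operatorname{type}(F)$.

We use the following standard facts of ergodic theory; see [16]. Let $\lambda$ be a stationary law. Write $\nu_X$ for its ergodic component at $X$, that is, for its conditional law given the shift-invariant $\sigma$-field.

* For each Borel set $A$, we have $\nu_X(A)>0$ for $\lambda$-almost every $X\in A$.
* The entropies satisfy $h(\lambda)=\int h(\nu_X)\,d\lambda(X)$.
* By Birkhoff's theorem for $\theta$ and for $\theta^{-1}$, $\lambda$-almost every $X$ satisfies
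$$\operatorname{type}(X^+)=\nu_X,\qquad \operatorname{type}(X^-)=R\nu_X.\tag{2.1}$$

### 2.3. Local limits

Consider a sequence of measures of mass at most one on $k$-tuples of finite walks, all of whose lengths tend to infinity. The sequence *converges locally* if the mass of every event determined by finitely many steps converges.

By diagonal extraction and Kolmogorov's extension theorem, every such sequence has a subsequence that converges locally to a measure on $k$-tuples of infinite walks. Total masses converge along this subsequence. Inequalities between measures pass to the limit, since it suffices to check them on events determined by finitely many steps.

### 2.4. Two theorems of Kesten

We quote only two substantial results about self-avoiding walk. Both are from [10]; see also [13, Theorems 7.2.3 and 7.3.4].

**Theorem 2.2 (pattern theorem).** *Let $w$ be a finite word of steps that occurs arbitrarily many times in suitable walks. There is $\varepsilon>0$ such that, for all large $n$, the $\mathsf W_n$-probability that $w$ occurs fewer than $\varepsilon n$ times is at most $e^{-\varepsilon n}$.*

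**Theorem 2.3 (ratio limit theorem).** *As $n\to\infty$, $c_{n+2}/c_n\to\mu^2$.*

Let $\alpha$ be a subsequential local limit of $\mathsf W_n$. At most $c_{n-2j}$ elements of $\mathrm{SAW}_n$ have a given first $2j$ steps. Theorem 2.3 therefore yields
$$\alpha\big(\text{the walk begins with }\omega\big)\le\mu^{-2\lfloor m/2\rfloor}\le\mu^{1-m},\qquad\omega\in\mathrm{SAW}_m.\tag{2.2}$$

## 3. Step one: the joined walk is stationary

Let $\rho_{n,m}$ be the restriction of $\mathsf W_n\times\mathsf W_m$ to pairs of walks that avoid each other. Its total mass is $q(n,m)$. The conclusion of this step is the following.

**Proposition 3.1.** *Suppose that, along a sequence of pairs $(n,m)$ with $\min\{n,m\}\to\infty$, the measures $\mathsf W_n$, $\mathsf W_m$ and $\rho_{n,m}$ converge locally to $\alpha$, $\alpha'$ and $\rho$. Then $\rho\le\alpha\times\alpha'$, and $\rho$ is a $\theta^2$-invariant measure on $\Omega$.*

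### 3.1. A pair of enclosing patterns

Write $\mathrm E,\mathrm N,\mathrm W,\mathrm S$ for the steps $1,i,-1,-i$. The *short pattern* and the *long pattern* are the words
$$\mathrm{N\,W\,NNN\,EEE\,SSS\,W\,S}\qquad\text{and}\qquad\mathrm{N\,W\,NNN\,ESENE\,SSS\,W\,S}.$$
When started at $(1,-1)$, each visits all twelve boundary vertices of the square $[0,3]^2$ and ends at $(2,-1)$. The long pattern also visits the interior vertices $(1,2)$ and $(2,2)$. Copies of the long pattern separated by four east steps form a walk, so Theorem 2.2 applies to it.

We record three properties.

**(a)** *Distinct occurrences of these patterns never share a step.* Indeed, both words begin with $\mathrm{NW}$, neither contains $\mathrm{NW}$ anywhere else, and neither ends with $\mathrm N$. Consequently, exchanging one occurrence for the other pattern creates and destroys no further occurrences.

**(b)** *Such an exchange preserves self-avoidance.* The parts of the walk before and after the occurrence are attached to it outside the square. They cannot visit the boundary of the square, and so they never enter the square. In particular, the origin lies outside it.

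**(c)** *If $\gamma'$ arises from $\gamma$ by such an exchange, then a walk avoids $\gamma$ if and only if it avoids $\gamma'$.* The two vertex sets differ only in the interior of the square. A walk from the origin that avoids either of them cannot reach this interior.

### 3.2. A coupling of lengths $n$ and $n+2$

**Lemma 3.2.** *Fix $L\ge1$. There are couplings of $\Gamma\sim\mathsf W_n$ and $\Gamma'\sim\mathsf W_{n+2}$ under which, with probability tending to one, the two walks have the same first $L$ steps and $\Gamma'$ arises from $\Gamma$ by exchanging one short pattern for a long one.*

**Proof.** Let $a=a(\gamma)$ and $b=b(\gamma)$ be the numbers of short and long patterns in $\gamma$. Set $\xi=a/(b+1)$, and write $\mathbb E_n$ for expectation under $\mathsf W_n$. We first show that $\xi\to\mu^2$ in probability.

Draw an arrow from $\gamma\in\mathrm{SAW}_n$ to $\gamma'\in\mathrm{SAW}_{n+2}$ for each exchange of a short pattern for a long one. By (a) and (b), exactly $a(\gamma)$ arrows leave $\gamma$, and exactly $b(\gamma')$ arrows enter $\gamma'$. Along each arrow, $b(\gamma')=b(\gamma)+1$. Summing $1/b(\gamma')$ over all arrows gives
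$$\mathbb E_n\,\xi=c_n^{-1}\,\#\{\gamma'\in\mathrm{SAW}_{n+2}:b(\gamma')\ge1\}.$$
Exchanging an ordered pair of short patterns gives, in the same way,
$$\mathbb E_n\,\frac{a(a-1)}{(b+1)(b+2)}=c_n^{-1}\,\#\{\gamma''\in\mathrm{SAW}_{n+4}:b(\gamma'')\ge2\}.$$
By Theorems 2.2 and 2.3, these two quantities tend to $\mu^2$ and $\mu^4$. Moreover,
$$\xi^2-\frac{a(a-1)}{(b+1)(b+2)}=\frac{a(a+b+1)}{(b+1)^2(b+2)}.$$
The right-hand side is $O(1/n)$ when $b\ge\varepsilon n$, and it is always $O(n^2)$. Its mean therefore tends to zero by Theorem 2.2. Hence $\mathbb E_n\,\xi^2\to\mu^4$, and $\xi\to\mu^2$ in probability. Since $b\to\infty$ in probability, so does $a$.

Now give each arrow $(\gamma,\gamma')$ the mass
$$\min\Big\{\frac1{c_n\,a(\gamma)},\ \frac1{c_{n+2}\,b(\gamma')}\Big\}.$$
The two marginals of this measure are bounded above by $\mathsf W_n$ and $\mathsf W_{n+2}$. Its total mass equals $\mathbb E_n\min\{1,\xi c_n/c_{n+2}\}$, which tends to one.

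At most $L$ short patterns involve any of the first $L$ steps. The arrows that alter one of these have total mass at most $\mathbb E_n\min\{1,L/a\}$, which tends to zero. Discard these arrows, and complete the remaining measure arbitrarily to a coupling. ∎

### 3.3. Proof of Proposition 3.1

The inequality $\rho\le\alpha\times\alpha'$ is inherited from the finite measures. A failure of avoidance is witnessed by finitely many steps, so $\rho$ is carried by $\Omega$.

Regard $\rho_{n,m}$ as a measure on injective paths indexed by $\{-n,\dots,m\}$. Let $A$ be an event determined by finitely many steps. Apply Lemma 3.2 to one arm, while keeping the other arm fixed. By (c), the avoidance event is unchanged when the coupling succeeds. Thus
$$\rho_{n+2,m}(A)=\rho_{n,m}(A)+o(1),\qquad\rho_{n,m+2}(A)=\rho_{n,m}(A)+o(1).$$

The shift by two is a bijection from paths indexed by $\{-n,\dots,m+2\}$ to paths indexed by $\{-n-2,\dots,m\}$. Hence
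$$c_n\,c_{m+2}\;\rho_{n,m+2}(\theta^{-2}A)=c_{n+2}\,c_m\;\rho_{n+2,m}(A).$$
The ratio of the two prefactors tends to one by Theorem 2.3. Passing to the limit gives $\rho(\theta^{-2}A)=\rho(A)$. ∎

## 4. Step two: avoiding a fixed walk bounds the winding

This section is deterministic. Its aim is the next result.

**Proposition 4.1.** *Let $F$ and $G$ be infinite walks, and let $t\ge1$ be an integer. If both $F$ and $\theta^tF$ avoid $G$, then $|W_t(F)|\le4\pi$.*

We extend walks to real times by linear interpolation. An infinite walk is then a simple curve that tends to infinity. Two walks that avoid each other give curves that meet only at the origin.

For $u>0$, let $A(F,u)$ be the continuous determination of the argument of $F_u/\sigma_0(F)$ that vanishes for $u\le1$. This is the angle that $F$ has swept around its starting point. We need two lemmas about it.

**Lemma 4.2.** *For every infinite walk $F$ and integer $t\ge1$,*
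$$\lim_{u\to\infty}\big(A(F,u)-A(\theta^tF,u-t)\big)=W_t(F).$$

**Proof.** The function $(s,u)\mapsto(F_u-F_s)/\sigma_0$ is continuous and non-zero on the convex set $\{0\le s<u\}$. Let $\Theta(s,u)$ be its continuous argument, normalised by $\Theta(0,1)=0$. Then $\Theta(0,u)=A(F,u)$.

On $E_j=\{j\le s<u\le j+1\}$, the function $\Theta$ is constant. If $j-1\le s\le j\le u\le j+1$, then
$$F_u-F_s=(j-s)\sigma_{j-1}+(u-j)\sigma_j .$$
This vector lies in the sector of angle $|\tau_j|$ spanned by the two steps. The value of $\Theta$ on $E_j$ thus exceeds its value on $E_{j-1}$ by $\tau_j$. It follows that $\Theta=W_t$ on $E_t$, and hence that
$$\Theta(t,u)=W_t+A(\theta^tF,u-t)\qquad\text{for }u>t.$$

As $s$ runs over $[0,t]$, the point $F_u-F_s$ stays within distance $t$ of $F_u$. Since $|F_u|\to\infty$, we have $\Theta(t,u)-\Theta(0,u)\to0$. ∎

**Lemma 4.3.** *Let $D$ be a bounded open convex set that contains the closed unit disc. Let the infinite walks $F$ and $G$ avoid each other, and let $u$ and $u'$ be the times at which they first reach $\partial D$. Then $|A(F,u)-A(G,u')|<2\pi$.*

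**Proof.** The first steps of $F$ and $G$ differ. Choose arguments $\beta$ of $\sigma_0(F)$ and $\beta'$ of $\sigma_0(G)$ with $\beta-\beta'\in(0,2\pi)$.

Let $p(z)=\inf\{r>0:z\in rD\}$, so that a non-zero point $z$ is determined by $p(z)$ and its argument. Consider the following three paths in the strip $[0,1]\times\mathbb R$:
$$\begin{aligned}
s&\mapsto\big(p(G_s),\ \beta'+A(G,s)\big),&&0\le s\le u',\\
s&\mapsto\big(p(F_s),\ \beta+A(F,s)\big),&&0\le s\le u,\\
s&\mapsto\big(p(G_s),\ \beta'+2\pi+A(G,s)\big),&&0\le s\le u'.
\end{aligned}$$
Here we set $A(\cdot,0)=0$. Each path crosses the strip from left to right. The middle path is disjoint from the other two, because $F$ avoids $G$ and the three starting points are distinct.

Disjoint crossings of a strip end in the vertical order in which they begin. Hence
$$\beta+A(F,u)-\beta'-A(G,u')\in(0,2\pi).$$
Subtracting $\beta-\beta'\in(0,2\pi)$ proves the lemma. ∎

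**Proof of Proposition 4.1.** Set $F'=\theta^tF$ and $v=F_t\neq0$, so that $F'_s=F_{t+s}-v$. Let $D$ be as in Lemma 4.3, and let $u_D$ and $u'_D$ be the times at which $F$ and $F'$ first reach $\partial D$. Comparing each of these walks with $G$, we find that
$$|A(F,u_D)-A(F',u'_D)|<4\pi.\tag{4.1}$$

To apply Lemma 4.2, we would like the two exit times to differ by exactly $t$. Let $\ell:\mathbb C\to\mathbb R$ be a non-zero real-linear map with $\ell(v)=0$. Then $\ell(F'_s)=\ell(F_{t+s})$ for all $s\ge0$.

Suppose first that $\ell$ is unbounded along $F$. For large $h$, let $u$ be the first time at which $|\ell(F_u)|=h$. Then $u>t$, and $u-t$ is the corresponding time for $F'$. Take
$$D=\{z:|\ell(z)|<h,\ |z|<r\},$$
with $r$ so large that $F_{[0,u]}$ and $F'_{[0,u-t]}$ lie in $\{|z|<r\}$. Then $u_D=u$ and $u'_D=u-t$. As $h\to\infty$, we have $u\to\infty$, so (4.1) and Lemma 4.2 give $|W_t|\le4\pi$.

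Suppose instead that $\ell$ is bounded along $F$. Then $F$ tends to infinity within a strip parallel to $v$, and so it eventually remains in one end of this strip. The direction $F_u/|F_u|$ therefore converges, and so does its continuous argument $A(F,u)$. The same applies to $F'$. By Lemma 4.2, the two limits differ by $W_t$. Applying (4.1) to discs of radius tending to infinity again gives $|W_t|\le4\pi$. ∎

## 5. Step three: broken symmetry

**Definition 5.1.** An ergodic stationary law $\nu$ is *confined* if there is a deterministic infinite walk $G$ such that $\nu(X^+\text{ avoids }G)>0$.

### 5.1. Confined laws are not symmetric

**Proposition 5.2.** *Let $\nu$ be confined. Then the variables $W_t$, $t\ge1$, are tight under $\nu$. Moreover, $R\nu\ne\nu$, and $\zeta\nu\ne\nu$ for $\zeta\in\{i,-1,-i\}$.*

**Proof.** Call a measurable function $\varphi:\Omega\to\mathbb R$ a *lift* if, $\nu$-almost surely,
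$$e^{i\varphi}=\sigma_0\qquad\text{and}\qquad\varphi\circ\theta-\varphi=\tau_1.$$
The difference of two lifts is shift-invariant. By ergodicity, it is almost surely a constant in $2\pi\mathbb Z$.

*A lift exists.* Let $S=\{X:X^+\text{ avoids }G\}$, where $G$ is chosen so that $\nu(S)>0$. Almost surely, $\theta^tX\in S$ for infinitely many $t\ge1$. If $s<t$ are two such times, then Proposition 4.1 gives
$$|W_t(X)-W_s(X)|=|W_{t-s}(\theta^sX)|\le4\pi .$$
Hence
$$f(X)=\limsup_{t\to\infty,\ \theta^tX\in S}W_t(X)$$
is almost surely finite. Since $W_{t+1}(X)=\tau_1(X)+W_t(\theta X)$, we have $f=\tau_1+f\circ\theta$.

We also have $\sigma_0\circ\theta=\sigma_0e^{i\tau_1}$. Thus $\sigma_0e^{if}$ is shift-invariant, and it almost surely equals a constant $e^{i\kappa}$. The function $\varphi=\kappa-f$ is a lift.

*Tightness.* This follows from $W_t=\varphi\circ\theta^t-\varphi$ and stationarity.

*Rotations.* Suppose that $\zeta\nu=\nu$, where $\zeta=e^{i\beta}\ne1$. Rotation preserves turns, so $X\mapsto\varphi(\zeta X)-\beta$ is a lift. For some integer $j$, we then have
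$$\varphi(\zeta X)=\varphi(X)+\beta+2\pi j\qquad\text{almost surely}.$$
But $\varphi(\zeta X)$ and $\varphi(X)$ have the same law, and no probability law on $\mathbb R$ equals a non-zero translate of itself. This is a contradiction.

*Reversal.* Suppose that $R\nu=\nu$, and set $\psi(X)=\varphi(R\theta X)+\pi$. Since $\sigma_0(R\theta X)=-\sigma_0(X)$, we have $e^{i\psi}=\sigma_0$.

Let $Y=R\theta^2X$. Then $\theta Y=R\theta X$. The first two steps of $Y$ are $-\sigma_1(X)$ and $-\sigma_0(X)$, so $\tau_1(Y)=-\tau_1(X)$. Therefore
$$\psi(\theta X)-\psi(X)=\varphi(Y)-\varphi(\theta Y)=-\tau_1(Y)=\tau_1(X),$$
and $\psi$ is a lift. It follows that $\varphi(R\theta X)-\varphi(X)$ is almost surely a fixed odd multiple of $\pi$. Since $R\theta$ preserves $\nu$, we reach the same contradiction as before. ∎

### 5.2. The joined walk is confined

Let $\rho$ be a non-zero measure as in Proposition 3.1, with total mass $\delta$. Since $\rho$ is $\theta^2$-invariant,
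$$\lambda=\frac1{2\delta}\big(\rho+\rho\circ\theta^{-1}\big)\tag{5.1}$$
is a stationary law, and $\rho\le2\delta\lambda$. Let $\nu_X$ denote the ergodic components of $\lambda$.

**Proposition 5.3.** *For $\lambda$-almost every $X$, the law $\nu_X$ is confined. Consequently, for $\rho$-almost every pair $(P,F)$, both walks have types, $\operatorname{type}(F)$ is confined, and*
$$\operatorname{type}(P)=R\operatorname{type}(F).\tag{5.2}$$

**Proof.** For an infinite walk $F$, set $g(F)=\alpha(\{P:P\text{ avoids }F\})$. The measure $\rho$ is carried by avoiding pairs and is bounded above by $\alpha\times\alpha'$. Hence
$$\rho\big(g(X^+)=0\big)\le\int_{\{g=0\}}g\,d\alpha'=0.$$

Let $G_1,G_2,\dots$ be independent samples of $\alpha$. Any fixed $F$ with $g(F)>0$ almost surely avoids at least one of them. By Fubini's theorem, we may fix a realisation of this sequence for which the sets
$$S_j=\{X:X^+\text{ avoids }G_j\},\qquad j\ge1,$$
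cover $\rho$-almost all of $\Omega$.

For $\lambda$-almost every $X\in S_j$, we have $\nu_X(S_j)>0$, so that $\nu_X$ is confined. Thus $\nu_X$ is confined for $\rho$-almost every $X$. Since $\nu_{\theta X}=\nu_X$, the same is true for $\lambda$-almost every $X$. The remaining assertions follow from (2.1). ∎

## 6. Completing the proofs

### 6.1. Proof of Theorem 1.2

**(1)** Suppose that the probability in question stays bounded away from zero along some sequence of length vectors whose minimum tends to infinity. Restrict the joint law of $(\Gamma^1,\dots,\Gamma^k)$ to the event in the statement. Read indices modulo $k$.

Pass to a subsequence along which the following all converge locally: the restricted law, to a non-zero measure $\Pi$; each $\mathsf W_{n_j}$; and each $\rho_{n_j,n_{j+1}}$, to a measure $\rho^j$. The marginal of $\Pi$ on coordinates $j$ and $j+1$ is bounded above by $\rho^j$.

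By Proposition 5.3, $\Pi$-almost every tuple $(F^1,\dots,F^k)$ consists of walks of confined type, and satisfies
$$\operatorname{type}(F^j)=R\operatorname{type}(F^{j+1})\qquad\text{for all }j.$$
Since $k$ is odd and $R$ is an involution, one circuit of the cycle gives $\operatorname{type}(F^1)=R\operatorname{type}(F^1)$. This contradicts Proposition 5.2.

**(2)** If the assertion fails, we obtain in the same way a non-zero local limit $\Pi$ of the restricted laws of $(\Gamma^1,\Gamma^2)$. We may suppose that $\mathsf W_{n_1}$, $\mathsf W_{n_2}$ and $\rho_{n_1,n_2}$ also converge, the last of these to $\rho$. Then $\Pi\le\rho$.

The pair $(\Gamma^1,\zeta\Gamma^2)$ has the same law as $(\Gamma^1,\Gamma^2)$. The image of $\Pi$ under $(P,F)\mapsto(P,\zeta F)$ is therefore also bounded above by $\rho$. Applying (5.2) to both pairs, we find that $\Pi$-almost every $(P,F)$ satisfies
$$\operatorname{type}(F)=R\operatorname{type}(P)=\operatorname{type}(\zeta F)=\zeta\operatorname{type}(F).$$
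As $\operatorname{type}(F)$ is confined, this again contradicts Proposition 5.2. ∎

### 6.2. Proof of Theorem 1.3

The hypothesis provides a measure $\rho$ as in Proposition 3.1, of mass $\delta>0$. Define $\lambda$ by (5.1). From $\rho\le\alpha\times\alpha'$ and (2.2), we obtain
$$\rho\big(X^+\text{ begins with }\omega\big)\le\mu^{1-m},\qquad\omega\in\mathrm{SAW}_m.\tag{6.1}$$

**(1)** Summing (6.1) over one additional initial step bounds the corresponding mass under $\rho\circ\theta^{-1}$ by $4\mu^{-m}$. Thus $\lambda$ gives each word of length $m$ probability at most $C\mu^{-m}$, where $C$ does not depend on $m$. It follows that $H_m(\lambda)\ge m\log\mu-\log C$, and so $h(\lambda)\ge\log\mu$.

Every ergodic component has entropy at most $\log\mu$. Hence almost every component has entropy exactly $\log\mu$. By Proposition 5.3, we may choose such a component that is also confined. Proposition 5.2 shows that its winding is tight and that its four rotations are distinct.

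**(2)** For $\lambda$-almost every $X$, tightness gives $\sup_t\nu_X(|W_t|>K)\to0$ as $K\to\infty$. By dominated convergence, we may choose $K$ such that $\lambda(|W_t|>K)\le1/4$ for every $t$. Then
$$\rho(|W_t|\le K)\ge\delta/2\qquad\text{for every }t\ge0.$$
The variable $W_{m-1}$ is determined by the first $m$ steps of the future. By (6.1), at least $\tfrac12\delta\mu^{m-1}$ elements of $\mathrm{SAW}_m$ have winding in $[-K,K]$. ∎

### 6.3. Proof of Corollary 1.4

Since $c_{2n}\ge\mu^{2n}$,
$$q(n,n)\ge(c_n\mu^{-n})^{-2}.\tag{6.2}$$
Part (1) follows from Theorem 1.3(1) and (6.2).

For the other two parts, suppose that $c_n\mu^{-n}$ does not tend to infinity, since otherwise there is nothing to prove. Then $c_n\le C\mu^n$ along a subsequence, and (6.2) shows that Theorem 1.3 applies.

Along this subsequence, Theorem 1.3(2) gives $\mathsf W_n(|W_{n-1}|\le K)\ge c/C$. The hypothesis of part (2) therefore fails, which proves that part.

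For part (3), let $\nu$ be the law provided by Theorem 1.3(1). Choose $\zeta$ uniformly in $\{\pm1,\pm i\}$, and let $Z_m$ be the first $m$ steps of a sample of $\zeta\nu$. The four laws are distinct and ergodic, so word frequencies determine $\zeta$ from $Z_m$ with an error probability that tends to zero. By Fano's inequality, the mutual information $I(\zeta;Z_m)$ tends to $\log4$. Hence
$$\log c_m\ \ge\ H(Z_m)\ =\ H_m(\nu)+I(\zeta;Z_m)\ \ge\ m\log\mu+\log4-o(1),$$
as required. ∎
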